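\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Situation}[Theorem]{Situation}

\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{tr}
\newcommand{\DAc}{\DA_{\mathrm c}}
\newcommand{\Z}{\mathbb Z}
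\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z[\tfrac1p]}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uG}{\underline G}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\title{Motivic Hecke categories of positive depth in equal and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a tamely ramified reductive group over a $p$-adic field of absolute ramification index $e$. Bartling and \c{C}ilo\u{g}lu identified the $\Zp$-linear motivic Hecke categories of $G$ and of its equal-characteristic counterpart at parahoric level, over an algebraic closure of the residue field. We prove such a monoidal equivalence over the residue field itself, and for the Moy--Prasad subgroups $G_{x,r+}$ with $r<pe/(p-1)$. For $r\geq e$, which is beyond the closeness of the two fields, we need a condition on $p$ that holds for very good primes and always for $\GL_n$. Over the finite residue field, the bound $pe/(p-1)$ is optimal for every $p$-adic field.
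\end{abstract}
\maketitle

\section{Introduction}
The Hecke category of a reductive group can be built from Laurent series or from Witt vectors. In depth zero the two constructions are known to agree. Bando \cite{Ban} proved this for split groups and \'etale sheaves, by constructing a family of affine Grassmannians that contains both versions. Yun--Zhu \cite{YZ} treated quasi-split tame groups, monodromic sheaves and the Frobenius action, by writing affine Hecke categories as colimits of finite ones; see also \cite{LNVY}. Bartling--\c{C}ilo\u{g}lu \cite[Theorem 1.1]{BC} proved the motivic statement: over an algebraic closure of the residue field, the constructible $\Zp$-linear \'etale motives on the two parahoric Hecke stacks of a tame group form equivalent monoidal categories.

We determine how deep the level can be taken in this comparison. Let $F/\Q_p$ be a finite extension with ring of integers $\mcO$, uniformizer $\pi$, residue field $k_F$ and absolute ramification index $e$. The rings $\mcO/\pi^m$ and $k_F[t]/t^m$ are isomorphic exactly for $m\leq e$. The theory of close fields, for Galois groups \cite{Del} and for Hecke algebras \cite{Kaz,Lem,Gan15,Gan21}, therefore suggests a comparison in depth less than $e$. The correct bound turns out to be larger.

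Let $G$ be a connected reductive $F$-group that splits over a tame extension, and let $G^\flat$ be the associated group over $k_F(\!(t)\!)$ (Situation \ref{sit}). Let $H$ be their split form, with Lie algebra $\h$. We consider the condition
\begin{equation}\tag{GF}\label{GF}
\text{the $H_{\overline k_F}$-module $\Sym(\h_{\overline k_F})$ has a good filtration.}
\end{equation}
By Andersen--Jantzen \cite[4.3, 4.4]{AJ}, it holds if $p$ is very good for $H$, and it holds for every $p$ if $H$ is a product of general linear groups.

Let $k$ be $k_F$ or $\overline k_F$, and let $x$ be a rational point of the standard apartment of $G$ over $F$ or $\breve F$, respectively. For $K=G_{x,0}$ or $K=G_{x,r+}$ we have the perfect Hecke stacks
\[
\Hk^{\mathrm{Witt}}_{K,k}=[K\backslash LG/K]_k,\qquad
\Hk^{\mathrm{eq}}_{K,k}=[K^\flat\backslash LG^\flat/K^\flat]_k .
\]
Up to conjugacy, every Moy--Prasad subgroup has this form with $x$ and $r$ rational. We write $\DAc$ for constructible \'etale motives with bounded support.

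\begin{Theorem}\label{thm:intro}
Let $K=G_{x,0}$, or let $K=G_{x,r+}$ with $r$ rational and
\[
0\leq r<\frac{pe}{p-1}.
\]
If $r\geq e$, assume \eqref{GF}. Then there is a $\DAc(k,\Zp)$-linear equivalence of stable $\infty$-categories
\[
\DAc(\Hk^{\mathrm{eq}}_{K,k},\Zp)\simeq\DAc(\Hk^{\mathrm{Witt}}_{K,k},\Zp)
\]
that is monoidal for convolution. It matches the motives supported on any given union of $G_{x,0}$-double cosets.
\end{Theorem}

In the parahoric case and for $r<e$, the construction involves no choices beyond the Pappas--Zhu data. The case $K=G_{x,0}$, $k=\overline k_F$ is the statement of \cite[Theorem 1.1]{BC}. The case $k=k_F$, where $G$ need not be quasi-split, gives the descent suggested in \cite[Remark 1.3]{BC}. Taking traces of Frobenius yields the following.

\begin{Proposition}[Hecke algebras]\label{prop:intro}
In the situation of Theorem \ref{thm:intro} with $k=k_F$ and $K=G_{x,r+}$, the Hecke algebras of $(G(F),K)$ and $(G^\flat(k_F(\!(t)\!)),K^\flat)$ with coefficients in $\Zp$ are isomorphic. The isomorphism restricts to one between the group algebras of $G_{x,0}/G_{x,r+}$ and $G^\flat_{x,0}/G^\flat_{x,r+}$.
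\end{Proposition}

For $\GL_n$ this covers the principal congruence subgroups of level $m\leq\lceil pe/(p-1)\rceil$. When $p=2$, this is twice the closeness of the fields. Over $\Q_p$ it covers level $p^2$. At that level the complex group algebras of the two finite quotients were identified by Singla \cite{Sin} for $\GL_n$, and by Stasinski--Vera-Gajardo \cite{SV} for very good $p$.

\begin{Theorem}[Optimality]\label{thm:sharp}
For every $F$ there is a tamely ramified $F$-torus $G$ with the following property. If $r\geq pe/(p-1)$ and $K=G_{x,r+}$, there is no $\DAc(k_F,\Zp)$-linear monoidal equivalence between $\DAc(\Hk^{\mathrm{eq}}_{K,k_F},\Zp)$ and $\DAc(\Hk^{\mathrm{Witt}}_{K,k_F},\Zp)$.
\end{Theorem}

\begin{Remark}
Some condition on $p$ is needed in Theorem \ref{thm:intro} once $r\geq e$. The abelianization of $\SL_2(\Z/4)$ is $\Z/4$, whereas $\SL_2(\mathbb F_2[t]/t^2)$ is generated by involutions. Hence their rational group algebras differ, and the last assertion of Proposition \ref{prop:intro} would fail for $\SL_2$ over $\Q_2$ and $r=1$.
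\end{Remark}

\begin{Remark}
Theorem \ref{thm:sharp} shows that the bound cannot be improved uniformly in $G$ over $k_F$. It makes no claim over $\overline k_F$, or after adjoining $p$-power roots of unity to the coefficients; compare Hadas's theorem \cite{Had} on complex group algebras for large $p$. We also do not compare our parahoric equivalence with the functor of \cite{BC}.
\end{Remark}

\subsection{Method of proof}
We use a line $S$ in Bando's family, along which the loop group has the fibers $LG^\flat$ at $0$ and $LG$ at $1$. Inside the Hecke category over $S$ we single out a full monoidal subcategory of \emph{horizontal} motives. We then show that its restriction to each of the two fibers is an equivalence. Restriction is monoidal, so no coherence data have to be constructed.

For $r<e$ the family of groups $G_{x,0}/G_{x,r+}$ is constant, and horizontal means constant along $S$ on each Schubert stratum. For $r\geq e$ the family is in general not constant. It is, however, an extension of the constant group $G_{x,0}/G_{x,r/2+}$ by a constant vector group. In Section \ref{sec:cocycle} we show that the variation of this extension can be undone after Fourier transform, by an Artin--Schreier twist and a nonlinear change of the dual variable. Both come from a single cocycle on $H(W_2)$ with values in $\Sym^p\h$, which makes them compatible for all $x$. Every estimate in this step amounts to the inequality $pe-(p-1)r>0$. The step is a geometric form of the Clifford theory used in length two in \cite{Sin,SV}.

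In Section \ref{sec:hecke} we prove that horizontal motives are stable under convolution and under $*$-extension from strata. Both proofs are inductions along segments in the apartment. They use the factorization of Moy--Prasad groups along geodesics that is familiar from Schneider--Stuhler \cite{SS}. From \cite{BC} we use only the geometry of Schubert strata in the family. Section \ref{sec:algebras} proves Proposition \ref{prop:intro} and Theorem \ref{thm:sharp}.

\subsection*{Notation}
\begin{itemize}
\item $\breve W=W(\overline k_F)$, and $[\,\cdot\,]$ is the Teichm\"uller map. In contrast to \cite{BC}, the letter $e$ is the ramification index of $F/\Q_p$.
\item $t^{>j}$ is the ideal generated by the powers $t^i$ with $i>j$, and $\ct$ is the coefficient of $t^0$.
\item Schemes in characteristic $p$ are perfect, except in \S\ref{ss:finite}. We write pfp for perfectly finitely presented.
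\item $\DA$ denotes \'etale motives \cite{Ayo,CD}, extended to perfect schemes and quotient stacks as in \cite{BC}. We use the six operations, duality, homotopy invariance and \'etale descent. On pfp schemes over a finite or algebraically closed field, the constructible motives are the compact ones and they generate, and pullback to the geometric points is conservative.
\end{itemize}

\section{Recollections on Bando's family}
Fix a rational number $r$ with $0\leq r<pe/(p-1)$, and put
\[
\rho=pe-(p-1)r>0 .
\]
Note that $r<2e$.

\subsection{The group scheme and the family}
\begin{Situation}\label{sit}
Fix a pinning of $H$ with maximal torus $T$. The construction of Pappas--Zhu \cite{PZ}, in the form given by Levin \cite[\S3]{Lev}, provides a reductive group $\uG$ over $W(k_F)[t^{\pm1}]$ whose specialization at $t=\pi$ is $G$. We put $G^\flat=\uG_{k_F(\!(t)\!)}$. There are an integer $d$ prime to $p$ and a pinned automorphism $\gamma$ with $\gamma^d=1$ such that
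\begin{equation}\label{eq:G}
\uG_{\breve W[t^{\pm1}]}=\bigl(\Res_{\breve W[t^{\pm1/d}]/\breve W[t^{\pm1}]}H\bigr)^{\gamma},
\end{equation}
where $\gamma$ also multiplies $t^{1/d}$ by a primitive $d$-th root of unity. The Frobenius of $\uG$ is $\sigma=\Int(\mathbf g)\sigma^*$. Here $\sigma^*$ is the Frobenius of the quasi-split form, and $\mathbf g\in H_{\mathrm{ad}}(\breve W[t^{\pm1/d}])$ is $\gamma$-fixed and normalizes $T$.

Write $\mathbf g=t^\lambda\mathbf g_0$ with $\lambda$ a rational cocharacter and $\mathbf g_0\in H_{\mathrm{ad}}(\breve W)$. Put $\sigma_0=\Int(\mathbf g_0)\sigma^*$, a semilinear automorphism of $H_{\breve W}$. The element $\gamma(\mathbf g_0)\mathbf g_0^{-1}$ is a $d$-torsion point of $T_{\mathrm{ad}}$. So $\sigma_0$ normalizes the group generated by $\gamma$ and the Teichm\"uller points of $T_{\mathrm{ad}}$.

Until \S\ref{ss:descent}, the letter $k$ denotes either $\overline k_F$ or a finite extension of $k_F$. In the second case we take it so large that \eqref{eq:G} holds over $W(k)$ and the polynomials of Lemma \ref{lem:beta} are defined over $k$.
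\end{Situation}

Let $\mcA=X_*(T)^\gamma\otimes\Q$ be the rational apartment, and put $\mcN=N_H(T)(W(k)[t^{\pm1/d}])^\gamma$. An element $n\in\mcN$ acts on $\mcA$ in such a way that $t^{nx}nt^{-x}\in H(W(k))$. The group $\mcN$ surjects onto the Iwahori--Weyl group, because it contains the norms of the elements $\mu(t^{1/d})$, $\mu\in X_*(T)$, and the Tits lifts of the $\gamma$-fixed Weyl elements.

Let $S=\Spec k[s]^{\mathrm{perf}}$. For a perfect $S$-algebra $R$ put
\[
B^+(R)=W_{\mcO}(R)[\![t]\!]/(\pi-[s]t).
\]
This is the restriction of Bando's family \cite[\S2]{BC}, formed with the uniformizer $-\pi$, to the line $(\xi_1,\xi_2)=(-\pi+[s]t,t)$. The ring $B^+(R)$ is $t$-torsion free and $t$-adically complete, with $B^+(R)/t=R$. It equals $R[\![t]\!]$ if $s=0$, and $W_{\mcO}(R)$ with $t=\pi$ if $s=1$. In $B^+(R)$ we have $p=t^e\theta$ with $\theta=[s]^ep/\pi^e$. Hence
\begin{equation}\label{eq:close}
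B^+(R)/t^e=W(R)[\![t]\!]/(p,t^e)=R[t]/t^e .
\end{equation}
Let $\varpi\in\mcO(S)[t]$ be $t^e$ times the polynomial of degree $<e$ that represents $\theta$ modulo $t^e$. It is defined over $k_F$.

We use three loop groups:
\[
\wt\mcL(R)=\uG\bigl(W(R)[\![t]\!][1/t]\bigr),\qquad
\mcL^\flat(R)=\uG\bigl(R(\!(t)\!)\bigr),\qquad
\mcL(R)=\uG\bigl(B^+(R)[1/t]\bigr).
\]
The first two are defined over $k$ and the last one over $S$. An element $g\in\wt\mcL(R)$ has a reduction $g^\flat\in\mcL^\flat(R)$, and it defines a section $g_S$ of $\mcL$ over $\Spec R\times S$.

\subsection{Moy--Prasad subgroups and strata}
The following definitions apply to all three loop groups, after formally adjoining roots of $t$ to the coefficient ring. We decorate the resulting groups accordingly. For $x\in\mcA$, we call $t^xgt^{-x}$ the \emph{$x$-coordinate} of $g$, and similarly for elements of the Lie algebra and its dual. For $j\geq0$, the group $G_{x,j+}$ consists of the elements whose $x$-coordinate is integral and congruent to $1$ modulo $t^{>j}$. The lattice $\g_{x,j+}$ is defined in the same way.

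For $N$ sufficiently divisible, $\mu_N$ acts on $H_{W(k)}$ through $\gamma$ and the cocharacter $Nx$. An integral $x$-coordinate reduces modulo $t^{>0}$ to a fixed point of this action. Let $L_x$ be the identity component of the fixed point group; it is reductive. The parahoric $P_x$ consists of the elements with integral $x$-coordinate and reduction in $L_x$. For $y\in\mcA$, let $Q_{x,y}\subset L_x$ be the parabolic subgroup whose roots are nonnegative on $y-x$.

Cut $\mcA$ into facets by the hyperplanes on which a root of $H$ takes a value in $\{0,r/2,r\}+\frac1d\Z$. Write $x\preceq x'$ if $x$ lies in the closure of the facet of $x'$. Every segment has a subdivision $x_0,\dots,x_m$ in which consecutive points are comparable for $\preceq$.

\begin{Lemma}\label{lem:MP}
\begin{enumerate}
\item[(a)] There are bijections $\exp\colon\g_{x,j+}\to G_{x,j+}$ that agree on overlaps and commute with $g\mapsto g^\flat$ and $g\mapsto g_S$. They induce the Moy--Prasad isomorphisms $\g_{x,j+}/\g_{x,2j+}\simeq G_{x,j+}/G_{x,2j+}$.
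\item[(b)] If $z\in[x,y]$, then $G_{z,j+}$ is, as a scheme, the product of two subgroups $G^-\subset G_{x,j+}$ and $G^+\subset G_{y,j+}$. Both are exponentials of direct summands of $\g_{z,j+}$.
\item[(c)] The map $\wt P_x(R)\to P^\flat_x(R)$ is surjective. The image of $P_x\cap P_y$ in $L_x$ is $Q_{x,y}$, and $\wt P_x(R)\cap\wt P_y(R)$ surjects onto $Q_{x,y}(R)$.
\item[(d)] If $x\preceq x'$, then $G_{x,j+}\subset G_{x',j+}$ for $j\in\{0,r/2,r\}$, and $P_{x'}$ is the preimage of $Q_{x,x'}$ in $P_x$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The group $T\rtimes\langle\gamma\rangle$ is linearly reductive over $W(k)$. So there is an equivariant isomorphism from the formal completion of $\h$ to that of $H$ whose differential is the identity. Applying it in $x$-coordinates gives (a). For (b), factor in the open cell of $H$ attached to $y-x$. The first claim in (c) follows from (a) and the smoothness of $L_x$. The last one follows from $t^{-x}Q_{x,y}(W(R))t^x\subset\wt P_x(R)\cap\wt P_y(R)$.

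The remaining inclusions can be tested when $R$ is an algebraically closed field. The subgroups of $\mcL^\flat$ and $\mcL$ are then the usual Moy--Prasad groups of a tame group. Those of $\wt\mcL$ are cut out by the Moy--Prasad groups over the field $W(R)[1/p](\!(t)\!)$. So the inclusions are standard facts of Bruhat--Tits theory \cite{KP}.
\end{proof}

The closed subgroup $P_x\subset\mcL$ has the same geometric points as the positive loop group of the Pappas--Zhu group scheme \cite[Theorem 2.4]{BC}. The two are therefore equal. We can thus quote \cite[Proposition 2.2 and Lemmas 2.6, 2.7, 2.9]{BC}, after translating by $\mcN$ into the closure of one alcove.

\begin{Proposition}[Bando, Bartling--\c{C}ilo\u{g}lu]\label{prop:strata}
The quotient $\mcL/P_y$ is an ind-pfp scheme over $S$. It is stratified by the orbits $P_xnP_y/P_y$, $n\in\mcN$, which are indexed by the double cosets of the Weyl groups of $L_x$ and $L_y$ in the Iwahori--Weyl group. The closure of a stratum is a finite union of strata. The stratum of $n$ is the quotient of $P_x$ by $P_x\cap P_{ny}$, and the latter is the positive loop group of a smooth group scheme with connected fibers.
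\end{Proposition}

Put
\[
K_x=G_{x,r+},\qquad J_x=G_{x,r/2+},\qquad
\Pi_x=P^\flat_x/J^\flat_x,\qquad V_x=\g^\flat_{x,r/2+}/\g^\flat_{x,r+}.
\]
Since $r/2<e$, the identification \eqref{eq:close} gives
\begin{equation}\label{eq:const}
P_x/J_x=\Pi_x\times S,\qquad J_x/K_x=V_x\times S .
\end{equation}
The first identification sends $g_S$ to $g^\flat$ for $g\in\wt P_x$. The second sends $\exp(X)_S$ to $X^\flat$ for $X\in\wt\g_{x,r/2+}$. We write $\wt J_x$ for the kernel of $\wt P_x\to\Pi_x$. It is generated by $\exp(\wt\g_{x,r/2+})$ and the elements of $\wt P_x$ that are congruent to $1$ modulo $p$.

On $\h^*(R(\!(t^{1/d})\!))^\gamma$, let $v_x$ be the $t$-adic valuation of the $x$-coordinate, and put
\[
\Xi_x=\{v_x\geq-r\},\qquad \Xi^+_x=\{v_x\geq-r/2\}.
\]
The group $\wt\mcL$ acts on this space through $\mcL^\flat$. The pairing $\langle\zeta,X\rangle=\ct\zeta(X)$ identifies $\Xi_x/\Xi_x^+$ with $V_x^*$. By \eqref{eq:const}, each $\zeta\in\Xi_x$ defines an additive character $u\mapsto\langle\zeta,u\rangle$ of $J_x$. If $\zeta\in\Xi_x\cap\Xi_y$, the characters of $J_x$ and $J_y$ agree on $J_x\cap J_y$. If $x\preceq x'$, then $\Xi_{x'}\subset\Xi_x$ and $\Xi^+_{x'}\subset\Xi^+_x$.

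\section{A cocycle on the loop group}\label{sec:cocycle}

\subsection{Witt vectors of length two}\label{ss:finite}
Let $H_2$ be the algebraic group $A\mapsto H(W_2(A))$ on all $\overline k_F$-algebras. It acts on $\h^*$ through $H$. If $I\subset A$ has square zero, then so does $W_2(I)$, and the Teichm\"uller map $I\to W_2(I)$ is $W_2(A)$-linear. This gives a homomorphism
\[
\h\otimes I\longrightarrow H_2(A),\qquad X\longmapsto1+[X],
\]
which is equivariant for conjugation by $H_2(A)$.

\begin{Lemma}\label{lem:beta}
Assume \eqref{GF}. There exist
\begin{itemize}
\item a regular function $\beta(g,\chi)$ on $H_2\times\h^*$, homogeneous of degree $p$ in $\chi$,
\item a $1$-form $\eta$ on $\h^*$ whose coefficients are homogeneous of degree $p-1$,
\item an $H$-equivariant map $\phi\colon\h^*\to\h^*$, homogeneous of degree $p$,
\end{itemize}
all invariant under $\gamma$ and $\sigma_0$, with the following properties.
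\begin{enumerate}
\item[(a)] $\beta(gh,\chi)=\beta(g,h\chi)+\beta(h,\chi)$.
\item[(b)] $\beta(1+pX,\chi)=\chi(\overline X)^p$ for $X\in\h(W_2(A))$, and $\beta([z],\chi)=0$ for $z\in T(A)$.
\item[(c)] The derivative of $\beta(g,-)$ at $\chi$ in the direction $\delta$ is $\eta_{g\chi}(g\delta)-\eta_\chi(\delta)$.
\item[(d)] $\beta(1+[X],\chi)=\phi(\chi)(X)+\eta_\chi(X\cdot\chi)$ for $X\in\h\otimes I$ with $I^2=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By \eqref{GF} and Mathieu's tensor product theorem \cite{Mat}, the modules $\Sym^p\h$ and $\Sym^{p-1}\h\otimes\h$ have good filtrations. Hence their higher cohomology vanishes \cite[II.4.13]{Jan}.

The group $H_2$ is an extension of $H$ by the Frobenius twist $\h^{(1)}$, which embeds into $\Sym^p\h$ by $1+pX\mapsto\overline X^p$. As $H$ is affine, the extension is given by a Hochschild $2$-cocycle. This cocycle becomes a coboundary in $\Sym^p\h$. So the embedding extends to a crossed homomorphism $b\colon H_2\to\Sym^p\h$. Since $H^1(T,-)=0$, we can subtract a coboundary and assume that $b$ vanishes on the Teichm\"uller torus. Then $\beta(g,\chi)=b(g)(g\chi)$ satisfies (a) and (b).

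The differential $g\mapsto d(b(g))$ is a crossed homomorphism with values in $\Sym^{p-1}\h\otimes\h$. It kills $\h^{(1)}$, because $p$-th powers have differential zero. So it comes from $H$ and is a coboundary. This gives $\eta$ and (c).

By averaging we make $(\beta,\eta)$ invariant under $\gamma$. The $\gamma$-invariant solutions of (a)--(c) thus form a nonempty affine space. It is finite-dimensional, since two choices of $b$ differ by a coboundary. By (a)--(c), each solution is invariant under conjugation by the Teichm\"uller torus. So $\sigma_0$ acts semilinearly on this space, and it has a fixed point by Lang's theorem.

Define $\phi$ by (d). It remains to check that $\phi$ is equivariant. For $h=1+[X]$ we have $h\chi=\chi+X\cdot\chi$. So (a) and (c) give
\[
\beta(ghg^{-1},g\chi)-\beta(h,\chi)=\beta(g,h\chi)-\beta(g,\chi)=\eta_{g\chi}(g(X\cdot\chi))-\eta_\chi(X\cdot\chi).
\]
This says that $\phi(g\chi)(gX)=\phi(\chi)(X)$.
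\end{proof}

If $r\geq e$, we assume \eqref{GF} from now on and fix $\beta,\eta,\phi$ as in the lemma. If $r<e$, we take all three to be zero.

\subsection{The cocycle}
Let $R$ be a perfect $S$-algebra. Let $w\colon W(R)[\![t]\!]\to W_2(R[\![t]\!])$ be the continuous $W(R)$-algebra map with $w(t)=[t]$. It extends to all rational powers of $t$. For $g\in\wt\mcL(R)$ define
\begin{align*}
f(g,\zeta)&=\ct\bigl(\varpi^p\beta(w(g),\zeta)\bigr),&
\eta(\zeta;\delta)&=\ct\bigl(\varpi^p\eta_\zeta(\delta)\bigr),\\
c_x(\zeta)&=\eta(\zeta;\zeta_x^+),&
f_{x,y}(g,\zeta)&=f(g,\zeta)-c_x(g\zeta)+c_y(\zeta).
\end{align*}
Here $\zeta_x^+\in\Xi_x^+$ is obtained by deleting the terms of degree $<-r/2$ from the $x$-coordinate of $\zeta$. Lemma \ref{lem:beta}(a) gives
\begin{equation}\label{eq:cocycle}
f_{x,z}(gh,\zeta)=f_{x,y}(g,h\zeta)+f_{y,z}(h,\zeta).
\end{equation}
Since $w(t^x)$ is a Teichm\"uller point, we have $\beta(w(g),\zeta)=\beta(w(t^xgt^{-y}),t^y\zeta)$ for all $x,y$. Likewise $\eta$ and $\phi$ can be computed in $x$-coordinates for any $x$.

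We call $(g,\zeta)$ \emph{admissible for $(x,y)$} if $g\in\wt P_x\mcN\wt P_y$ and $\zeta\in\Xi_y\cap g^{-1}\Xi_x$.

\begin{Proposition}\label{prop:key}
\begin{enumerate}
\item[(a)] If $(g,\zeta)$ is admissible for $(x,y)$ and $\delta\in\Xi_y^+\cap g^{-1}\Xi_x^+$, then $f_{x,y}(g,\zeta+\delta)=f_{x,y}(g,\zeta)$.
\item[(b)] The map $\zeta\mapsto\zeta-\varpi^p\phi(\zeta)$ is a bijection of $\Xi_x$ that preserves $v_x$ of differences. Its inverse $\xi\mapsto\xi^\sharp$ does not depend on $x$, and $(g\xi)^\sharp=g\xi^\sharp$ for admissible $(g,\xi)$. In particular, $\sharp$ induces an automorphism of the $S$-scheme $V_x^*\times S$.
\item[(c)] For $h\in\wt J_x$ and $\xi\in\Xi_x$ we have
\[
\langle\xi^\sharp,h_S\rangle\equiv\langle\xi,h^\flat\rangle+f_{x,x}(h,\xi^\sharp)\quad\text{modulo }\{a^p-a:a\in R\}.
\]
\end{enumerate}
\end{Proposition}
\begin{proof}
(a) Consider a monomial of degree $p$ with integral coefficient. Suppose that all its variables have valuation $\geq-r$, and that at least two of its factors have valuation $\geq-r/2$. Then $\varpi^p$ times this monomial has valuation at least
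\[
pe-(p-2)r-r=\rho>0,
\]
so it has no constant term. For $\zeta\in\Xi_y$ and $\delta\in\Xi_y^+$ this gives
\begin{equation}\label{eq:c}
c_y(\zeta+\delta)=c_y(\zeta)+\eta(\zeta;\delta).
\end{equation}
Let $h\in n\wt P_y$ with $n\in\mcN$, and put $z=ny$. Then $t^zht^{-y}$ is integral. The same estimate and Lemma \ref{lem:beta}(c) give
\[
f(h,\zeta+\delta)=f(h,\zeta)+\eta(h\zeta;h\delta)-\eta(\zeta;\delta).
\]
Together with \eqref{eq:c} this proves the claim for $f_{z,y}(h,-)$. The claim for $f_{x,z}(1,-)=c_z-c_x$ follows from \eqref{eq:c} alone. In general $g=ah$ with $a\in\wt P_x$ and $h$ as above, and
\[
f_{x,y}(g,\zeta)=f_{x,x}(a,h\zeta)+f_{x,z}(1,h\zeta)+f_{z,y}(h,\zeta).
\]

(b) For $\zeta,\zeta'\in\Xi_x$ we have $v_x(\varpi^p\phi(\zeta)-\varpi^p\phi(\zeta'))\geq v_x(\zeta-\zeta')+\rho$. So $\xi^\sharp$ exists, and it is the limit of the iteration $\zeta\mapsto\xi+\varpi^p\phi(\zeta)$ started at $\xi$. This iteration does not involve $x$, and it is equivariant because $\phi$ is.

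(c) Put $\zeta=\xi^\sharp$. The group $\wt J_x$ acts trivially on $\Xi_x/\Xi_x^+$. By (a) and \eqref{eq:cocycle}, both sides are therefore additive in $h$. So it suffices to treat the two kinds of generators. We work in $x$-coordinates.

Suppose that $h\equiv1+pX$ modulo $p^2$, with $X$ integral. Then $h^\flat=1$. As $r<2e$, the class of $h_S$ in $V_x$ is $\varpi X^\flat$. The left side is thus $a=\ct(\varpi\zeta(X^\flat))$. If $r\geq e$, the right side is $a^p$ by Lemma \ref{lem:beta}(b). If $r<e$, both sides are zero.

Suppose that $h=\exp(X)$ with $X\in\wt\g_{x,r/2+}$. Modulo $t^{>r}$ the ideal $t^{>r/2}$ has square zero, and $w(h)$ becomes $1+[X^\flat]$. Changing $w(h)$ modulo $t^{>r}$ changes $\varpi^p\beta(w(h),\zeta)$ by an element of valuation greater than $pe-pr+r=\rho$. Hence Lemma \ref{lem:beta}(d) gives
\[
f(h,\zeta)=\langle\varpi^p\phi(\zeta),X^\flat\rangle+\eta(\zeta;X^\flat\cdot\zeta).
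\]
The element $h\zeta-\zeta-X^\flat\cdot\zeta$ has positive valuation, so \eqref{eq:c} gives $c_x(h\zeta)-c_x(\zeta)=\eta(\zeta;X^\flat\cdot\zeta)$. Therefore
\[
f_{x,x}(h,\zeta)=\langle\varpi^p\phi(\zeta),X^\flat\rangle=\langle\zeta-\xi,X^\flat\rangle,
\]
which is the claim.
\end{proof}

\section{Hecke stack}\label{sec:hecke}
Until \S\ref{ss:descent} the coefficient ring is $\Lambda=\Z[\frac1p,\zeta_p]$. The letter $C$ denotes an algebraically closed extension of $k$, and $Y$ denotes a pfp scheme over $k$ or over such a field $C$.

\subsection{Constant motives and convolution}
A motive on $Y\times S$ is \emph{constant} if it is a pullback from $Y$. By homotopy invariance, this pullback $\mathrm{pr}^*$ is fully faithful. So the constant motives form a localizing subcategory, and restriction to any $s\in S(k)$ identifies it with $\DA(Y)$. They are stable under tensor products and under the functors $u^*,u_!,u_*$ for morphisms $u$ in the variable $Y$. On constant motives, $u_*$ commutes with restriction to $s$, by smooth base change.

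\begin{Lemma}\label{lem:pointwise}
A motive on $Y\times S$ is constant if and only if its pullback to $S_C$ is constant for every geometric point $\Spec C\to Y$.
\end{Lemma}
\begin{proof}
The functor $\mathrm{pr}^*$ has a left adjoint that commutes with base change in $Y$. A motive is constant if and only if the unit of this adjunction is invertible on it. This can be checked at geometric points.
\end{proof}

Fix a nontrivial character $\Fp\to\Lambda^\times$. It cuts out an invertible summand $\AS$ of the direct image of $\Lambda$ under the Artin--Schreier cover of $\mathbb G_a$. For a function $a$, let $\AS(a)$ be the pullback of $\AS$ along $a$. Then $\AS(a+b)\simeq\AS(a)\otimes\AS(b)$ and $\AS(a^p-a)\simeq\Lambda$. The $!$-pushforward of $\AS$ to the point vanishes, because translations act trivially on the compactly supported motive of $\mathbb A^1$. As in \cite[1.2.2]{Lau}, it follows that the Fourier transform on a vector bundle is an equivalence which turns convolution into tensor product. It commutes with pullback in the base, hence also with the right adjoints of pullback.

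For $x,y\in\mcA$ put
\[
\mcH_{x,y}(Y)=\DAc\bigl(Y\times[K_x\backslash\mcL/K_y]\bigr).
\]
As in \cite[\S3.1]{BC}, this is defined using finite unions of strata and finite-dimensional quotients of $K_x$. The \v{C}ech nerve of $BK_x\to B\mcL$ is an algebra in correspondences over $S$. This makes $\mcH_{x,x}(Y)$ a monoidal $\infty$-category under $!$-convolution, and restriction to a fiber over $S$ is monoidal; see \cite[\S3.2]{BC} and \cite[\S8]{Zhu}.

The groups $G_{x,j+}$ are inverse limits of successive extensions of vector groups. Equivariance under them is therefore a property. So we may regard all $\mcH_{x,y}(Y)$ as full subcategories of one category of motives on $Y\times\mcL$, in which the convolution $M\star M'$ is well defined up to Tate twist and shift. We use the following notation.
\begin{itemize}
\item $\approx$ means isomorphism up to Tate twist and shift.
\item $\delta_g\star M$ and $M\star\delta_g$ are the translates of $M$ by $g_S$, for $g\in\wt\mcL$.
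\item $\int_Z$ is the $!$-pushforward along $Y\times Z\to Y$.
\item $\tau(M)\in\DAc(Y\times S)$ is the pullback of $M$ along the unit section.
\end{itemize}
Convolution and $\tau$ commute with pullback in $Y$ and with $\int_Z$.

\subsection{Elementary motives}
Let $Y=\Spec R$ and $\xi\in\Xi_x(R)$. Then $\xi^\sharp$ is a section of $\Xi_x$ over $Y\times S$. Let $\eps_{x,\xi}\in\mcH_{x,x}(Y)$ be the motive $\AS(-\langle\xi^\sharp,u\rangle)$ on $Y\times J_x$, extended by zero. It depends only on $\xi$ modulo $\Xi_x^+$.

\begin{Lemma}\label{lem:eps}
Let $Y=\Spec C$.
\begin{enumerate}
\item[(a)] For $h\in\wt J_x$ we have $\delta_h\star\eps_{x,\xi}\simeq\AS(\langle\xi^\sharp,h_S\rangle)\otimes\eps_{x,\xi}$. For $g\in n\wt P_x$ with $n\in\mcN$ we have $\delta_g\star\eps_{x,\xi}\simeq\eps_{nx,g\xi}\star\delta_g$.
\item[(b)] If $x\preceq x'$ and $\xi\in\Xi_{x'}$, then $\eps_{x,\xi}\star\eps_{x',\xi}\approx\eps_{x',\xi}\approx\eps_{x',\xi}\star\eps_{x,\xi}$.
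\item[(c)] If $z\in[x,y]$ and $\xi\in\Xi_x\cap\Xi_y$, then $\eps_{x,\xi}\star\eps_{z,\xi}\star\eps_{y,\xi}\approx\eps_{x,\xi}\star\eps_{y,\xi}$.
\item[(d)] Let $g\in\wt P_x\mcN\wt P_y$. If $\eps_{x,\xi_1}\star\delta_g\star\eps_{y,\xi_2}\neq0$, then there is an admissible pair $(g,\xi)$ with $g\xi\equiv\xi_1$ modulo $\Xi_x^+$ and $\xi\equiv\xi_2$ modulo $\Xi_y^+$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) is immediate. Under convolution, a multiplicative rank one motive on a group absorbs its restriction to any subgroup that is a pro-affine space. This gives (b). It also gives (c), after factoring $J_z$ as in Lemma \ref{lem:MP}(b).

For (d) we may assume $g=1$ by (a). Choose a geometric point of $S$ at which the convolution is nonzero. There it is supported on $J_xJ_y$, and by equivariance its stalk at $1$ is nonzero. This stalk is the integral of $\AS(\langle\xi_2^\sharp-\xi_1^\sharp,X\rangle)$ over $X\in\g_{x,r/2+}\cap\g_{y,r/2+}$. So the linear form vanishes, that is, $\xi_1^\sharp-\xi_2^\sharp\in\Xi_x^++\Xi_y^+$ at this point. Hence some $\zeta\in\Xi_x\cap\Xi_y$ is congruent to $\xi_1^\sharp$ modulo $\Xi_x^+$ and to $\xi_2^\sharp$ modulo $\Xi_y^+$. Applying Proposition \ref{prop:key}(b) to $\zeta$ gives $\xi_1-\xi_2\in\Xi_x^++\Xi_y^+$, which is the claim.
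\end{proof}

\begin{Definition}
The \emph{elementary motive} attached to an admissible pair $(g,\xi)$ for $(x,y)$ over $Y=\Spec R$ is
\[
E_{x,y}(g,\xi)=\AS\bigl(-f_{x,y}(g,\xi^\sharp)\bigr)\otimes\eps_{x,g\xi}\star\delta_g\star\eps_{y,\xi}\in\mcH_{x,y}(Y).
\]
\end{Definition}

It is supported on a single stratum. Over $C$ we have two invariance properties:
\begin{align}
E_{x,y}(g,\xi+\delta)&\approx E_{x,y}(g,\xi)&&\text{for }\delta\in\Xi_y^+\cap g^{-1}\Xi_x^+,\label{eq:inv1}\\
E_{x,y}(hgh',\xi)&\approx E_{x,y}(g,h'\xi)&&\text{for }h\in\wt J_x,\ h'\in\wt J_y.\label{eq:inv2}
\end{align}
The first follows from Proposition \ref{prop:key}(a) and (b). The second follows from \eqref{eq:cocycle}, Lemma \ref{lem:eps}(a) and Proposition \ref{prop:key}(c), since $\AS(a)$ is trivial for $a\in C$.

\begin{Proposition}\label{prop:products}
Let $E_i\in\mcH_{y_{i-1},y_i}(C)$, $1\leq i\leq m$, be elementary motives with $y_0=y_m$. Then $\tau(E_1\star\dots\star E_m)$ is constant.
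\end{Proposition}
\begin{proof}
Call an elementary motive \emph{short} if it has one of the following forms:
\begin{enumerate}
\item[(i)] $E_{nx,x}(h,\xi')$ with $n\in\mcN$ and $h\in n\wt P_x$;
\item[(ii)] $E_{x',x}(1,\xi')$ with $x\preceq x'$;
\item[(iii)] $E_{x,x'}(1,\xi')$ with $x\preceq x'$.
\end{enumerate}
Every $E_{x,y}(g,\xi)$ is a product of short ones. To see this, write $g=ah$ with $a\in\wt P_x$ and $h\in n\wt P_y$, and subdivide $[x,ny]$ by points $x_0,\dots,x_l$ such that consecutive ones are comparable. Lemma \ref{lem:eps}(a)--(c) and \eqref{eq:cocycle} give
\[
E_{x,y}(g,\xi)\approx E_{x,x}(a,h\xi)\star E_{x_0,x_1}(1,h\xi)\star\dots\star E_{x_{l-1},x_l}(1,h\xi)\star E_{ny,y}(h,\xi).
\]
So we may assume that $E_1,\dots,E_{m-1}$ are short. We argue by induction on $m$, for all $C$ simultaneously.

Let $m=1$ and $E_1=E_{x,x}(g,\xi)$. By Proposition \ref{prop:strata} and \eqref{eq:const}, the support misses the unit section unless $g\in\wt J_x$. In that case $E_1\approx\eps_{x,\xi}$ by \eqref{eq:inv2}, and $\tau(E_1)\approx\Lambda$.

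For the induction step we prove the following claim. The product $E_{m-1}\star E_m$ is zero, or elementary, or of the form $\int_UM$ where all geometric fibers of $M$ over $U$ are elementary. By Lemma \ref{lem:pointwise} this suffices. We assume that the product is nonzero and distinguish the three types of $E_{m-1}$.

(i) Consider $E_{nx,x}(h,\xi')\star E_{x,y}(g,\xi)$. By Lemma \ref{lem:eps}(d) and \eqref{eq:inv1} we may assume $\xi'=g\xi$. The product is then $E_{nx,y}(hg,\xi)$.

(ii) Consider $E_{x',x}(1,\xi')\star E_{x,y}(g,\xi)$, with $g=ah$ as above. Apply the Bruhat decomposition of $L_x(C)$ with respect to $Q_{x,x'}$ and $Q_{x,ny}$. By Lemma \ref{lem:MP}(c) and (d) we obtain $a^\flat=(a'n'a'')^\flat$ with
\[
a'\in\wt P_{x'},\qquad n'\in\mcN\cap\wt P_x,\qquad a''\in\wt P_x\cap\wt P_{ny}.
\]
By \eqref{eq:inv2} we may replace $a$ by $a'n'a''$, and then $g\in\wt P_{x'}\mcN\wt P_y$. As the product is nonzero, $\xi'\equiv g\xi$ modulo $\Xi_x^+$. So the product is an Artin--Schreier twist of $\eps_{x',\xi'}\star\delta_g\star\eps_{y,\xi}$. Lemma \ref{lem:eps}(d) gives a pair $(g,\xi'')$, admissible for $(x',y)$, with $g\xi''\equiv\xi'$ modulo $\Xi_{x'}^+$ and $\xi''\equiv\xi$ modulo $\Xi_y^+$. Then also $g\xi''\equiv g\xi$ modulo $\Xi_x^+$. By \eqref{eq:inv1} we may replace $(\xi',\xi)$ by $(g\xi'',\xi'')$. The product is then $E_{x',y}(g,\xi'')$ by \eqref{eq:cocycle}.

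(iii) Consider $E_{x,x'}(1,\xi')\star E_{x',y}(g,\xi)$. As in (i) we may assume $\xi'=g\xi$. With $\zeta=\xi^\sharp$, the product is
\[
\AS(-f_{x,y}(g,\zeta))\otimes\eps_{x',g\xi}\star\delta_g\star\eps_{y,\xi}.
\]
By \eqref{eq:const} we have $J_{x'}/J_x=U\times S$ for a closed subgroup $U\subset\Pi_x$. Lift the universal point of $U$ to $u\in\wt J_{x'}(U)$. Then
\[
\eps_{x',g\xi}\approx\int_U\AS(-\langle g\zeta,u_S\rangle)\otimes\eps_{x,g\xi}\star\delta_u .
\]
We have $ug\zeta-g\zeta\in\Xi_{x'}^+\subset\Xi_x^+$. So $f_{x',x'}(u,g\zeta)=f_{x,x}(u,g\zeta)$ by \eqref{eq:c}. Now Proposition \ref{prop:key}(c) for $x'$ and \eqref{eq:cocycle} identify the product with
\[
\int_U\AS(-\langle g\xi,u^\flat\rangle)\otimes E_{x,y}(ug,\xi).
\]
The first factor is trivial over each geometric point of $U$. This proves the claim.
\end{proof}

\subsection{Horizontal motives}
\begin{Definition}
A motive $M\in\mcH_{x,y}(Y)$ is \emph{horizontal} if $\tau(M_C\star E)$ is constant for every geometric point $\Spec C\to Y$ and every elementary $E\in\mcH_{y,x}(C)$. We denote the full subcategory of horizontal motives by $\mcC_{x,y}(Y)$.
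\end{Definition}

This subcategory is thick. By Lemma \ref{lem:pointwise} it is stable under tensoring with $\DAc(Y)$, under pullback in $Y$ and under $\int_Z$, and horizontality can be checked after surjective base change in $Y$. By Proposition \ref{prop:products}, elementary motives and their products are horizontal.

Let $j\colon X=[K_x\backslash P_xnP_y/K_y]\to[K_x\backslash\mcL/K_y]$ be a stratum. We call a motive $M$ on $Y\times X$ horizontal if $j_!M$ is. An elementary motive lives on one stratum. So a motive on the Hecke stack is horizontal if and only if its $*$-restrictions to all strata are.

Lift the universal points of the affine schemes $\Pi_x$ and $\Pi_y$ to $a\in\wt P_x(\Pi_x)$ and $b\in\wt P_y(\Pi_y)$, and put $g=anb$. Consider
\[
q\colon V_x\times\Pi_x\times\Pi_y\times V_y\times S\longrightarrow X,\qquad(v,a,b,v')\longmapsto vg_Sv'.
\]
By \eqref{eq:const} the source is $P_x/K_x\times_SP_y/K_y$. By Proposition \ref{prop:strata}, at finite level $q$ is a torsor under a perfectly smooth connected quotient of $P_x\cap P_{ny}$. So $q^*$ is conservative and $q^*\approx q^!$.

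Let $Z\subset V_x^*\times\Pi_x\times\Pi_y\times V_y^*$ be the set of points $(g\xi,a,b,\xi)$ with $(g,\xi)$ admissible. It is a trivial vector subbundle over $\Pi_x\times\Pi_y$, with fiber $(\Xi_x\cap\Xi_{ny})/(\Xi_x^+\cap\Xi_{ny}^+)$. Choose an admissible pair $(g,\xi)$ over $Z$ that represents the universal point, and put
\[
E_Z=E_{x,y}(g,\xi),\qquad E'_Z=E_{y,x}(g^{-1},g\xi).
\]

\begin{Proposition}\label{prop:stratum}
Let $s\in S(k)$.
\begin{enumerate}
\item[(a)] The horizontal motives on $Y\times X$ form the thick subcategory generated by the motives $\int_ZA\otimes E_Z$ with $A\in\DAc(Y\times Z)$.
\item[(b)] Restriction to $s$ is an equivalence from this subcategory to $\DAc(Y\times X_s)$.
\item[(c)] Let $u\colon U\to Y\times X$ be a locally closed immersion such that $q^{-1}(U)$ is the preimage of a locally closed subscheme of $Y\times\Pi_x\times\Pi_y$. If $M$ is horizontal, then so are $u_!u^*M$ and $u_*u^*M$. The formation of $u_*u^*M$ commutes with restriction to $s$.
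\end{enumerate}
\end{Proposition}
\begin{proof}
Define
\[
\Theta\colon\DA(Y\times X)\longrightarrow\DA(Y\times Z\times S),\qquad\Theta(M)=\tau(j_!M\star E'_Z).
\]
By \eqref{eq:inv1} and \eqref{eq:inv2}, every elementary motive over $C$ on $P_yn^{-1}P_x$ is a fiber of $E_Z'$. So by Lemma \ref{lem:pointwise} a constructible $M$ is horizontal if and only if $\Theta(M)$ is constant.

Take the Fourier transform of $q^*M$ along $V_x\times V_y$, and pull it back by the automorphism $\sharp\times\sharp$. The result is the family
\[
\tau\bigl(j_!M\star\eps_{y,\xi_2}\star\delta_{g^{-1}}\star\eps_{x,\xi_1}\bigr)
\]
in the variables $(\xi_1,a,b,\xi_2)$. By Lemma \ref{lem:eps}(d) it is supported on $Z$. Its restriction to $Z$, tensored with $\AS(f_{x,y}(g,\xi^\sharp))$, is $\Theta(M)$. Hence $\Theta$ is conservative and preserves colimits. Up to twist and shift, its left adjoint is $\Theta^L(A)=\int_ZA\otimes E_Z$. Both functors and their adjunction are compatible with restriction to $s$.

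This description also shows that $\Theta$ turns $u_!u^*$ and $u_*u^*$ into the corresponding functors for an immersion into $Y\times Z$. Those preserve constant motives and commute on them with restriction to $s$. This proves (c).

(a) The motives $\Theta^L(A)$, with $A$ constant and constructible, are horizontal and compact. Let $\mathcal D$ be the localizing subcategory they generate. For $M$ horizontal, choose a triangle $M'\to M\to M''$ with $M'\in\mathcal D$ and $M''\in\mathcal D^\perp$. Then $\Theta(M'')$ is constant and right orthogonal to all constant motives. So it vanishes, and $M''=0$. Thus $M$ is a compact object of $\mathcal D$, and it lies in the thick subcategory generated by the $\Theta^L(A)$.

(b) For $A$ constant and $M$ horizontal we have
\[
\Map(\Theta^LA,M)=\Map(A,\Theta M)\simeq\Map(A_s,(\Theta M)_s)=\Map((\Theta^LA)_s,M_s).
\]
By (a), restriction is fully faithful. Its image is thick, since the source is idempotent complete. The image contains the motives $(\Theta^LA)_s$, and these are compact generators because $\Theta_s$ is conservative.
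\end{proof}

\begin{Corollary}\label{cor:conv}
Convolution maps $\mcC_{x,y}(Y)\times\mcC_{y,z}(Y)$ to $\mcC_{x,z}(Y)$.
\end{Corollary}
\begin{proof}
By localization and Proposition \ref{prop:stratum}(a), it suffices to convolve two generators $\int_{Z_i}A_i\otimes E_{Z_i}$. The result is $\int_{Z_1\times Z_2}A_1\otimes A_2\otimes E_{Z_1}\star E_{Z_2}$, which is horizontal by Proposition \ref{prop:products}.
\end{proof}

We need two kinds of invertible horizontal motives. For $g\in n\wt P_x(Y)$ put
\[
\Phi(g)=\int_{\xi\in V_x^*}E_{nx,x}(g,\xi)\in\mcC_{nx,x}(Y).
\]
This is the translate by $g$ of a motive on $J_x/K_x$ whose Fourier transform is $\otimes$-invertible. We have $\Phi(g^{-1})\star\Phi(g)\approx\Phi(1)$, and $\Phi(1)$ is the unit of $\mcH_{x,x}$ up to twist and shift. In particular the unit is horizontal. For $x\preceq x'$ put
\[
\iota=\int_{\xi\in V_{x'}^*}E_{x,x'}(1,\xi)\in\mcC_{x,x'}(k),\qquad
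\iota'=\int_{\xi\in V_{x'}^*}E_{x',x}(1,\xi)\in\mcC_{x',x}(k).
\]
As in Lemma \ref{lem:eps}(b), both are motives on $J_{x'}/K_{x'}$, and their Fourier transforms are inverse to each other. So they act on $\mcH_{x',y}(Y)\subset\mcH_{x,y}(Y)$ by mutually inverse autoequivalences, up to twist and shift. For $M\in\mcH_{x',y}(Y)$, Corollary \ref{cor:conv} gives
\begin{equation}\label{eq:iota}
M\in\mcC_{x',y}(Y)\iff\iota\star M\in\mcC_{x,y}(Y).
\end{equation}

Convolution with $\Phi(g)$ commutes with restriction to strata, and so does convolution with $\iota$ or $\iota'$ for the strata of $\mcH_{x',y}$. These functors are equivalences, over $S$ and over $s$. Hence they also commute with $*$-extension from strata and with its base change morphism.

\subsection{Comparison of the special fibers}
\begin{Proposition}\label{prop:costandard}
Let $M$ be a horizontal motive on a stratum $Y\times X$. Then $j_*M$ is horizontal, and $(j_*M)_s\to j_{s,*}M_s$ is an isomorphism for $s\in S(k)$.
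\end{Proposition}
\begin{proof}
Convolving on the right with $\Phi(n^{-1})$ and replacing $y$ by $ny$, we reduce to the stratum $P_xP_y$. Let $\mathrm P(x,y)$ be the assertion for this stratum and all $Y$. The assertion $\mathrm P(y,y)$ holds because $P_y$ is closed. After subdividing $[x,y]$, it suffices to prove the following two implications for $x\preceq x'$. We write $j$ and $j'$ for the inclusions of $P_xP_y$ and $P_{x'}P_y$.

\emph{$\mathrm P(x,y)$ implies $\mathrm P(x',y)$.} Let $u$ be the inclusion of $P_{x'}P_y$ in $P_xP_y$. By Lemma \ref{lem:MP}(c) and (d), its preimage under $q$ is the preimage of $Q_{x,x'}Q_{x,y}\subset L_x$. Let $M$ be horizontal for $(x',y)$ on $P_{x'}P_y$. By \eqref{eq:iota}, $u_!(\iota\star M)$ is horizontal for $(x,y)$. By Proposition \ref{prop:stratum}(c), $u_*(\iota\star M)$ is horizontal and compatible with restriction to $s$. By $\mathrm P(x,y)$ the same holds for $j_*u_*(\iota\star M)=\iota\star j'_*M$. We conclude by \eqref{eq:iota}.

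\emph{If $x'\in(x,y]$, then $\mathrm P(x',y)$ implies $\mathrm P(x,y)$.} In this case $Q_{x,x'}=Q_{x,y}$. Let $\mcB$ be the perfect flag variety $L_x/Q_{x,y}$ over $k$, and put
\[
D=\{(aP_{x'},g):g\in aP_{x'}P_y\}\subset\mcB\times P_xP_y .
\]
The preimage of $D$ under $q$ is the preimage of the graph of $\Pi_x\to\mcB$. So $D$ is closed and projects isomorphically onto $P_xP_y$.

Let $M$ be horizontal for $(x,y)$ on $P_xP_y$. Let $M_D$ be its pullback to $D$, regarded as a motive with parameters in $Y\times\mcB$. It is horizontal by Proposition \ref{prop:stratum}(c). Since $\mcB$ is proper, $j_*M=\int_{\mcB}j_*M_D$. So it suffices to prove the assertion for $M_D$. We may do this after pulling back along the smooth surjection $\Pi_x\to\mcB$ and convolving on the left with $\Phi(a^{-1})$, where $a\in\wt P_x(\Pi_x)$ lifts the universal point. This produces a motive $M'$, horizontal for $(x,y)$ with parameters in $Y\times\Pi_x$, that is supported on the closed subset $P_{x'}P_y$ of $P_xP_y$.

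The motive $M'$ is left $K_{x'}$-equivariant. Indeed, its pullback to $P_{x'}\times P_y$ is invariant under right translation of the first factor by $K_x$ and by $K_{x'}\cap K_y$, because $K_x$ is normal in $P_{x'}$ and $K_y$ is normal in $P_y$. By Lemma \ref{lem:MP}(b) it is then invariant under $K_{x'}$, which is normal in $P_{x'}$.

By \eqref{eq:iota}, $\iota'\star M'$ is therefore horizontal for $(x',y)$. Applying $\mathrm P(x',y)$ to it and convolving with $\iota$ gives the assertion for $M'$.
\end{proof}

\begin{Theorem}\label{thm:main}
For all $x,y\in\mcA$, all $Y$ and all $s\in S(k)$, restriction is an equivalence
\[
\mcC_{x,y}(Y)\xrightarrow{\ \sim\ }\DAc\bigl(Y\times[K_x\backslash\mcL/K_y]_s\bigr).
\]
A horizontal motive vanishes on a stratum if and only if its restriction to $s$ does.
\end{Theorem}
\begin{proof}
Let $M\in\mcC_{x,y}(Y)$, and let $M'$ be horizontal on a stratum. Propositions \ref{prop:stratum}(b) and \ref{prop:costandard} give
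\[
\Map(M,j_*M')=\Map(j^*M,M')\simeq\Map(j_s^*M_s,M'_s)=\Map(M_s,(j_*M')_s).
\]
The motives $j_*M'$ generate $\mcC_{x,y}(Y)$ as a stable category. Indeed, let $N$ be horizontal and supported on a finite closed union of strata, and let $j$ be an open stratum of this union. By Proposition \ref{prop:costandard}, the fiber of $N\to j_*j^*N$ is horizontal, and it is supported on a smaller closed union. This proves full faithfulness. Essential surjectivity and the last assertion follow from Proposition \ref{prop:stratum}(b) and localization.
\end{proof}

\subsection{Monoidality and descent}\label{ss:descent}
\begin{proof}[Proof of Theorem \ref{thm:intro}]
We first keep $\Lambda$ and the field $k$ of Situation \ref{sit}. The full subcategory $\mcC_{x,x}(k)\subset\mcH_{x,x}(k)$ contains the unit and is stable under convolution and under $\DAc(k)$. It therefore inherits a $\DAc(k)$-linear monoidal structure. By Theorem \ref{thm:main}, the restrictions to $s=0$ and $s=1$ are linear monoidal equivalences
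\begin{equation}\label{eq:zigzag}
\DAc(\Hk^{\mathrm{eq}}_{K,k},\Lambda)\xleftarrow{\ \sim\ }\mcC_{x,x}(k)\xrightarrow{\ \sim\ }\DAc(\Hk^{\mathrm{Witt}}_{K,k},\Lambda)
\end{equation}
for $K=G_{x,r+}$, and they respect supports.

For $K=G_{x,0}$ take $r=0$. Then $V_x=0$ and $P_x/K_x=L_x\times S$, and $\Phi(g)$ acts as translation by $g$. Call a motive on $[P_x\backslash\mcL/P_x]$ horizontal if its pullback to $[K_x\backslash\mcL/K_x]$ is. By descent, $\DAc([P_x\backslash\mcL/P_x])$ is the limit of the categories $\mcH_{x,x}(L_x^{2i})$, $i\geq0$. The transition functors are composites of pullbacks in the parameter and translations. So they preserve horizontal motives, and passing to the limit in Theorem \ref{thm:main} shows that restriction to $s$ is again an equivalence on horizontal motives.

The unit at level $P_x$ is horizontal. Let $M$ and $M'$ be horizontal. By descent along $\mcL/K_x\to\mcL/P_x$, the pullback of their convolution is a colimit of twists and shifts of the motives $\int_{L_x^i}M\star M'$, where $\star$ is formed at level $K_x$. Constant motives are closed under colimits, so this pullback is horizontal. Hence \eqref{eq:zigzag} also holds at parahoric level.

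It remains to descend. The group $\Fp^\times=\Gal(\Lambda/\Zp)$ acts on all the categories above. An element $c\in\Fp^\times$ sends $E_{x,x}(g,\xi)$ to $E_{x,x}(g,c\xi)$, because $f_{x,x}$ and $\phi$ are homogeneous of degree $p$ and $c^p=c$. So $\Fp^\times$ preserves the horizontal motives.

Suppose that $k$ is finite and $x$ is fixed by $\sigma$. Then $\mcL$, $P_x$ and $K_x$ are defined over $k_F$. The Frobenius $\sigma=\Int(t^\lambda)\sigma_0$ preserves $\mcN$, $\wt P_x$ and the degrees in $x$-coordinates. By Lemma \ref{lem:beta} it is compatible with $f$, $c_x$ and $\phi$. So it permutes the elementary motives, and $\Gal(k/k_F)$ preserves the horizontal motives as well.

Thus \eqref{eq:zigzag} is equivariant for $\Fp^\times$, and in the finite case for $\Fp^\times\times\Gal(k/k_F)$. Constructible \'etale motives satisfy Galois descent in the coefficients and in the base field. Taking homotopy fixed points proves the theorem over $\overline k_F$ and over $k_F$, respectively.
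\end{proof}

\section{Hecke algebras and optimality of the bound}\label{sec:algebras}
In this section we work over $k_F$ with coefficients in $\Zp$. We let $K=G_{x,r+}$ with $r\geq0$ arbitrary, and we give $K$ volume one.

\begin{Lemma}\label{lem:trace}
A $\DAc(k_F)$-linear monoidal equivalence $\DAc(\Hk^{\mathrm{eq}}_{K,k_F})\simeq\DAc(\Hk^{\mathrm{Witt}}_{K,k_F})$ induces, by traces of Frobenius, an isomorphism of the Hecke algebras with coefficients in $\Zp$.
\end{Lemma}
\begin{proof}
Let $\mcH$ be either category. For $M\in\mcH$, let $\tr_M$ be the Frobenius trace function of its $\ell$-adic realization. By Lang's theorem it is a $K$-biinvariant function on the group of rational points. The Grothendieck group of $\DAc(k_F,\Q)$ is generated by Chow motives \cite{Bon}, so the values of $\tr_M$ are rational and independent of $\ell$. They are $\ell$-integral for all $\ell\neq p$, so they lie in $\Zp$. By the trace formula, $\tr$ is a ring homomorphism from $K_0(\mcH)[\frac1p]$ to the Hecke algebra. It is surjective, as one sees from the constant motives on single $K$-double cosets.

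It remains to describe its kernel in terms of the $\DAc(k_F)$-module $\mcH$. Regard $M,M'\in\mcH$ as motives on a pfp closed subscheme of the quotient of the loop group by $K$. Let $h$ be its structure morphism and $\mathbb D$ its Verdier duality. The functor $A\mapsto\Map(A\otimes M,M')$ on $\DAc(k_F)$ is represented by the dual of $h_!(M\otimes\mathbb DM')$. So the module structure determines the Frobenius trace of the latter motive, which is
\[
\sum_{gK}\tr_M(g)\tr_{\mathbb DM'}(g).
\]
The functions $\tr_{\mathbb DM'}$ span the Hecke algebra. Hence the kernel of $\tr$ is the left radical of this pairing.
\end{proof}

Proposition \ref{prop:intro} follows from Lemma \ref{lem:trace} and Theorem \ref{thm:intro}. For its second assertion, use that the equivalence matches the motives supported on the parahorics.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $E$ be the unramified quadratic extension of $F(\mu_p)$, and let $G=\Res_{E/F}\mathbb G_m$. This torus is tame. Let $d$ be the ramification index of $E/F$, let $k_E$ be the residue field of $E$, and put $\nu=[k_E:\Fp]\geq2$. The group of rational points of $G^\flat$ is $(E^\flat)^\times$ for a local field $E^\flat$ of characteristic $p$ with residue field $k_E$.

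Let $r\geq pe/(p-1)$ and $m=\lfloor dr\rfloor$. Since $p-1$ divides $de$, we have $m\geq pde/(p-1)$. On both sides, $K$ is the group $U^{m+1}$ of principal units of level $m+1$. The rational Hecke algebras are therefore
\[
\Q[\Z\times k_E^\times\times A]\quad\text{and}\quad\Q[\Z\times k_E^\times\times A^\flat],\qquad
A=U^1_E/U^{m+1}_E,\quad A^\flat=U^1_{E^\flat}/U^{m+1}_{E^\flat}.
\]
Suppose that an equivalence exists. By Lemma \ref{lem:trace} these algebras are isomorphic. Their subalgebras of elements algebraic over $\Q$ are $\Q[k_E^\times\times A]$ and $\Q[k_E^\times\times A^\flat]$. Counting homomorphisms from these to $\Q(\zeta_p)$ shows that $A/A^p$ and $A^\flat/(A^\flat)^p$ have the same dimension over $\Fp$.

As $m+1>pde/(p-1)$, every element of $U^{m+1}_E$ is a $p$-th power in $U^1_E$. Moreover $U_E^1\simeq\mu_{p^\infty}(E)\times\Z_p^{[E:\Q_p]}$ and $\mu_p\subset E$. Hence
\[
\dim A/A^p=\nu de+1 .
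\]
In characteristic $p$, the $p$-th power map sends $U^i/U^{i+1}$ isomorphically onto $U^{pi}/U^{pi+1}$. Hence
\[
\dim A^\flat/(A^\flat)^p=\nu\cdot\#\{1\leq i\leq m:p\nmid i\}.
\]
The second number is divisible by $\nu$ and the first is not, a contradiction.
\end{proof}

\end{document}
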